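# Counting closed geodesics by length and self-intersection, from Mirzakhani to Huber

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the asymptotic number of closed geodesics of length at most $L$ with at most $K$ self-intersections on a closed hyperbolic surface. The formula is explicit, and it holds uniformly over the whole range between the polynomial growth of Mirzakhani and the exponential growth of Huber.

## 1. Introduction

The number of closed geodesics on a hyperbolic surface depends dramatically on how often they may cross themselves. Let $X$ be a closed oriented hyperbolic surface of genus $g$, and put $q=|\chi(X)|$. Let $n_X(L,K)$ be the number of oriented primitive closed geodesics of length at most $L$ with at most $K$ self-intersections.

For fixed $K$, Mirzakhani [M1, M2] (see also [ES]) proved that $n_X(L,K)\sim\mathfrak c_X(K)L^{6g-6}$. With no restriction on crossings, Huber [Hu] found $e^L/L$. Lalley [La] showed that a typical geodesic has $\kappa L^2$ self-intersections, where $\kappa=1/(2\pi^2q)$, up to an error of order $L$ which has a limit law. This describes the count when $K\ge\kappa L^2-O(L)$.

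Between these two ends, the literature contains only bounds, due to Sapir [Sa], Torkaman [To] and Parlier [P]. Parlier's upper bound, which also covers multicurves, is a polynomial in $L$ times $e^{2\pi\sqrt{(q+1)K}}$. For $K=\varepsilon L^2$ with $\varepsilon$ small, he gives a lower bound with exponent $\pi\sqrt{2qK}$, and asks whether this exponent is correct as $\varepsilon\to0$.

Our goal is an asymptotic formula for the entire intermediate range. It involves all the hyperbolic structures on the surface. For $Y$ in Teichmüller space $\mathcal T$, let $\mathcal L_Y$ be its Liouville current, normalized to have length $1$ on $Y$. Then $I(X,Y)=\ell_X(\mathcal L_Y)\ge1$ is Thurston's length on $X$ of a random geodesic of $Y$. Let $dY=\prod d\ell_i\,d\tau_i$ be the Weil–Petersson measure and $Z_Y$ the Selberg zeta function. Set
$$\Theta(Y)=\sqrt{Z_Y'(1)/Z_Y(2)},\qquad c_g=2^{1/2-q}(2\pi^3q)^{-3q/2},\qquad T=\pi\sqrt{2qK}.$$

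**Theorem 1.1.** *As $\min(T,L-T)\to\infty$,*
$$n_X(L,K)\sim c_g\,T^{3g-4}e^{T}\int_{\{Y\in\mathcal T\,:\,I(X,Y)\le L/T\}}\Theta(Y)\,dY.$$

No other relation between $K$ and $L$ is assumed. Bounded $T$ is the case treated by Mirzakhani, and $L-T$ bounded above is the case treated by Huber and Lalley.

The integral appears because a geodesic of $X$ with too few crossings looks like a typical geodesic of another hyperbolic surface.

**Theorem 1.2.** *Fix $0<\varepsilon<\kappa$, let $K=\varepsilon L^2$, and choose $\gamma$ uniformly among the geodesics counted by $n_X(L,K)$. As $L\to\infty$, the current $\gamma/T$ converges in law to $\mathcal L_Y$, where the law of $Y$ is proportional to $\Theta(Y)\,dY$ on $\{I(X,Y)\le\sqrt{\kappa/\varepsilon}\}$.*

Theorem 1.1 also determines how far Mirzakhani's formula extends.

**Corollary 1.3.** *The asymptotic $n_X(L,K)\sim\mathfrak c_X(K)L^{6g-6}$ holds uniformly for $K=o(L^2)$. There is no $\varepsilon>0$ for which it holds uniformly for $K\le\varepsilon L^2$.*

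Along the way we prove a bound of Parlier's type in which the exponential rate and both powers are optimal.

**Theorem 1.4.** *For all $L,K\ge1$, we have $n_X(L,K)\le C_X\,L^{6g-6}K^{-(3g-2)/2}e^{\pi\sqrt{2qK}}$.*

The proof has three parts. First, we count multicurves on train tracks exactly and bound the proportion that are connected. This gives Theorem 1.4, and shows that few curves escape to the thin part of moduli space. Second, the same count, applied in finite covers, shows that Liouville currents are the only currents of maximal entropy for given self-intersection. Curves far from all of them are therefore exponentially rare. Third, we count curves near $\mathcal L_Y$ by Laplace's method in infinitely many variables. The resulting determinant gives $\Theta(Y)$.

**Origin of ideas.** Our starting point is Parlier's encoding of curves by words whose inversions are crossings [P], which is related to the bijection of Gessel and Reutenauer [GR]. Revealing a permutation one value at a time, as in Lemma 3.2, is familiar from the Mallows model [GP]. The curve $e^{-x}+e^{-y}=1$ of Section 4 is both the limit shape of partitions [V] and Bonahon's equation for Liouville currents [Bo]. Treating self-intersection as a quadratic form in Gaussian fluctuations is due to Lalley [La], and the variances we need are of the kind computed in [LRS]. The use of a metric adapted to each curve comes from Aougab and Souto [AS].

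## 2. Setup and preliminary results

We write $d=3q=6g-6$ and denote the mapping class group by $\mathrm{Mod}$. A *curve* is an oriented primitive free homotopy class. A *multicurve* is a finite multiset of unoriented curves, and its self-intersection number is $k(\Gamma)=\frac12i(\Gamma,\Gamma)$. Positive constants $C,c$ may change from line to line and may depend on $X$.

We use geodesic currents as in [Bo]. The intersection form is continuous, weighted curves are dense, and the sets $\{\ell_X\le A\}$ are compact. Put
$$\Lambda(\mu)=\pi\sqrt{q\,i(\mu,\mu)},$$
so that $k(\gamma)\le K$ means $\Lambda(\gamma)\le T$. We have $\ell_Y(\mu)=\pi^2q\,i(\mathcal L_Y,\mu)$. Hence $\Lambda(\mathcal L_Y)=1$ and $I$ is symmetric.

A current $\mu$ is *filling* if it has positive intersection with every non-zero current. In that case, by compactness,
$$\mu'\to\mu\quad\Longrightarrow\quad i(\mu',\cdot)/i(\mu,\cdot)\to1\ \text{ uniformly.}\tag{2.1}$$

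We rely on the following results.

**(A) Liouville currents** [Bo, Theorem 13]. A current $\mu$ equals $\pi^2q\,\mathcal L_Y$ for some $Y$ if and only if
$$e^{-\mu([\xi_1,\xi_2]\times[\xi_3,\xi_4])}+e^{-\mu([\xi_2,\xi_3]\times[\xi_4,\xi_1])}=1$$
for all cyclically ordered $\xi_1,\dots,\xi_4\in\partial\mathbb H$.

**(B) Length functions** [W1, W2, Mc]. Normalize the Weil–Petersson metric by $|\beta|^2_{WP}=2\int|\beta|^2\,d\mathrm{area}$ on harmonic Beltrami differentials, so that its volume is $dY$. The function $I(X,\cdot)$ is proper and real-analytic. Its only critical point is $X$, where its value is $1$ and its Hessian is $|\cdot|_{WP}^2/(3\pi q)$. All derivatives of $Y\mapsto\ell_Y(\mu)$ depend continuously on $(Y,\mu)$, because the normalized complex lengths form a normal family on quasi-Fuchsian space.

**(C) Large deviations** [Ki]. View $\mu$ as a flip-invariant measure on $T^1X$. Let $H(\mu)$ be $\ell_X(\mu)$ times the entropy of the normalized measure under the geodesic flow. This function is homogeneous and upper semicontinuous. As $T\to\infty$, the quantity $\frac1T\log\#\{\gamma:\gamma/T\in\mathcal U\}$ has upper limit at most $\sup_{\mathcal U}H$ if $\mathcal U$ is compact. It has lower limit at least $\sup_{\mathcal U}H$ if $\mathcal U$ is open.

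**(D) Adapted metrics** [AS, Theorem 1.2]. Every filling curve $\mu$ satisfies $\ell_Y(\mu)\le C\Lambda(\mu)$ for some $Y$. By (2.1), this extends to filling currents.

**(E) Orbit counting** [RS, ES]. The group $\mathrm{Mod}$ acts properly on the open set of filling currents. For such a current, $\#\{\varphi\in\mathrm{Mod}:\ell_X(\varphi\mu)\le R\}\sim\mathfrak m(\mu)R^d$ with $\mathfrak m(\mu)>0$. By (2.1), this is locally uniform and $\mathfrak m$ is continuous. Also, there are $O(R^d)$ simple multicurves of length at most $R$ [M1].

## 3. Encoding and counting curves on tracks

### 3.1. A product formula

A *track* is an oriented surface made of finitely many rectangles, called *switches*, and strips, called *bands*. Each end of a band is either free or attached to the left or right side of a switch. The ends on each side are ordered from top to bottom.

A *route* runs along bands and crosses switches from side to side. A *system* is a finite multiset of unoriented routes, each either closed and primitive, or an *arc* joining two free ends. Its *weights* are the numbers $m_b$ of passages along the bands. They are *balanced*: the two sides of a switch $s$ have the same total weight $n_s$.

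A *crossing* is a pair of passages along a common route, containing at least one switch, which separate at both ends of that route and exchange sides between the two ends. Let $k(\Gamma)$ count crossings with multiplicity. They correspond to linked pairs of lifts, so for closed routes $k(\Gamma)$ is the self-intersection number in the track.

Put $(z)_n=\prod_{j=1}^n(1-z^j)$. Let $a(\Gamma)=\prod(z)_m$, where $m$ runs over the multiplicities of the distinct arcs of $\Gamma$.

**Lemma 3.1.** *Summing over the systems with given balanced weights,*
$$\sum_\Gamma\frac{z^{k(\Gamma)}}{a(\Gamma)}=\frac{\prod_s(z)_{n_s}}{\prod_b(z)_{m_b}}.$$

*Proof.* Discard bands and switches of weight zero, and induct on $\sum n_s^2$. If there is no switch, the formula is clear. Otherwise pick a switch $s$. If $s$ and a single band form an annular component, that component contributes a factor $1$ to both sides.

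If not, insert a new switch in the middle of every band with both ends on $s$. This changes neither side of the formula. The new switches have weights less than $n_s$, with sum at most $n_s$. The sum of their squares is therefore less than $n_s^2$.

We now remove $s$. Let $a_i$ and $b_j$ be the weights of the bands on its left and right, which are now all distinct. Fix the numbers $m_{ij}$ of passages from band $i$ to band $j$. Replace $s$ and these bands by one band of weight $m_{ij}$ for each pair $(i,j)$. At the far end of the old band $i$, attach the bands $(i,j)$ as if they had left $s$ sorted by $j$ and had run parallel. Proceed symmetrically on the right.

Systems with the matrix $(m_{ij})$ correspond to systems on the new track. They keep all their crossings except those whose common route is $s$ alone. There are $\mathrm{inv}=\sum_{i<i',\,j>j'}m_{ij}m_{i'j'}$ of these. By induction, it remains to check that
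$$\sum_{(m_{ij})}\frac{z^{\mathrm{inv}}}{\prod(z)_{m_{ij}}}=\frac{(z)_{n_s}}{\prod(z)_{a_i}\prod(z)_{b_j}}.$$
By MacMahon's formula [An, Chapter 3], words with $b_j$ letters equal to $j$ are counted by inversions by $(z)_{n_s}/\prod(z)_{b_j}$. Cutting each word into blocks of lengths $a_i$, and using the same formula in each block, gives the identity. ∎

### 3.2. Connected systems

**Lemma 3.2.** *Fix balanced weights on a track with no free ends, and suppose that some switch has weight at least $T\ge2$. Let $\Omega:\mathbb Z\to(0,\infty)$ be such that $\log\Omega$ is $(A/T)$-Lipschitz. Choose a system with probability proportional to $\Omega(k(\Gamma))$. The probability that it is a single route of multiplicity one is at most $C_AT^{-1/2}$, where $C_A$ depends only on $A$.*

*Proof.* Put $m_b$ labelled strands in each band, and choose a bijection between the two sides of each switch. Reading the $j$-th power of a route as $j$ copies of it, we obtain a system. Each system arises from exactly $\prod m_b!$ choices. Indeed, the $j$-fold coverings of a circle, weighted by the inverse of their number of automorphisms, have total weight $1$. So we may choose the bijections with probability proportional to $\Omega(k)$.

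*Reduction to one switch.* Condition on the bijections at all switches except $s$. We may assume that no closed route has formed. The strands then form paths of first return to $s$. Group these into bands according to their routes. No such route is a proper initial part of another, so their ends can be ordered by the way they separate.

This gives a track with one switch. Its crossings are the old crossings whose common route contains $s$, and the number of other crossings is already determined. We thus have the same problem, with a translate of $\Omega$.

*Lowering the weight.* Suppose there is one switch, of weight $n\ge2$. If each side has only one band end, the probability is zero. Otherwise, on one side, say the left, the top or the bottom end has weight $n'\le n/2$. Reveal the partners of its strands.

Unless a closed route appears, we are left with a one-switch problem of weight $n-n'$. To see this, merge the other left ends into one band at a new switch, and apply the reduction to that switch. By repeating this step, we may assume that $T/2\le n\le T$.

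*The estimate.* Let $u$ be the number of strands with both ends on the left, which is also the number with both ends on the right. Put
$$f(n,u)=\frac1n\prod_{j=1}^u\frac{2j}{2j-1}\le\frac C{\sqrt n}.$$
We prove by induction on $n\le T$ that the probability is at most $e^{Cn/T}f(n,u)$. This is clear for $n=1$.

Exchanging the partners of two strands changes $k$ by at most $3n$. Indeed, draw the glued curves in minimal position with each other and with the vertical midline of the switch. There are at most $k+n$ double points, the excess coming from proper powers. Reconnecting two strands along the midline adds at most $2n$.

Now reveal the $n'$ partners one at a time. When $m\ge n/2$ paths remain, each possible partner has conditional probability $(1+O(n/T))/m$. Let $\rho$ be the factor by which $f$ changes, with $\rho=0$ if a route closes.

- If the current path has an end on each side, one partner gives $\rho=0$ and the others give $\frac m{m-1}$.
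- If it has both ends on the left, $2u$ partners give $\frac m{m-1}(1-\frac1{2u})$ and the others give $\frac m{m-1}$.

In both cases the uniform average of $\rho$ is $1$, and that of $|\rho-1|$ is $O(1/m)$. The true conditional expectation of $\rho$ is therefore at most $1+C/T$. This completes the induction. ∎

### 3.3. Closed surfaces

Let $P=\{c_1,\dots,c_{d/2}\}$ be a pants decomposition, and let $D_P$ be the group generated by its Dehn twists. For integers $n_i\ge0$, put $\hat n=\prod\max(n_i,1)$.

**Lemma 3.3.** *For $T\ge2$, there are at most $C\hat n\,T^{-d/2-1}e^T$ orbits under $D_P$ of curves with $\Lambda(\gamma)\le T$ and $i(\gamma,c_i)=n_i$ for all $i$.*

*Proof.* We first count multicurves with these intersection numbers. We allow $c_i$ as a component only if $n_i>0$.

*Gluing.* Cut along $P$ and discard the components $c_i$. This gives a *pattern* $\mathcal A$, that is, a multiset of non-peripheral curves and essential arcs in the pairs of pants, with endpoints free to slide. Let $k(\mathcal A)$ count the linked pairs of lifts, up to deck transformations, that end on no common boundary line. Define $a(\mathcal A)$ as for systems.

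Build a track with one band for each distinct arc of $\mathcal A$, weighted by its multiplicity. For each $i$ with $n_i>0$, add a switch and a band of weight $t_i$ which together run once around $c_i$. Attach the arcs from one side of $c_i$ to the left of the switch, above this band. Attach those from the other side to the right, below it. The lifted arcs leaving a lift $\tilde c_i$ on a given side are ordered by the positions of their other ends, and we attach one period of this sequence in its planar order.

A curve that crosses $P$ is uniquely described by a cyclic sequence of arcs, with an integer number of turns around some $c_i$ between consecutive arcs. It is a route exactly when none of these integers is negative. The weight $t_i$ is the total number of turns around $c_i$ plus the multiplicity of $c_i$.

A twist adds $1$ to each number of turns, and so adds $n_i$ to $t_i$. Each orbit therefore has exactly one representative with $N\le t_i<N+n_i$ whenever $n_i>0$. The set of orbits for which this representative is a system increases with $N$ and exhausts all orbits.

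The self-intersection number of such a multicurve is $k(\mathcal A)$ plus its number of crossings. Indeed, consider two lifted routes that meet a common $\tilde c_i$. If they share no switch, they enter and leave $\tilde c_i$ in the same order and are unlinked. Otherwise they share a single segment, and at each end of it they separate in the order of their endpoints at infinity.

Since $(z)_{n_i+t_i}/(z)_{t_i}\to1$ coefficientwise, Lemma 3.1 gives
$$\sum_{\text{orbits with pattern }\mathcal A}z^{k(\Gamma)}=\hat n\,\frac{z^{k(\mathcal A)}}{a(\mathcal A)}.\tag{3.1}$$

*One pair of pants.* Fix boundary numbers $n_1,n_2,n_3$ with even sum, and let $F=\sum z^{k(\mathcal A)}/a(\mathcal A)$ over the patterns in one pair of pants. We claim that $F=(z)_\infty^{-3}$.

Confine the endpoints to one interval on each boundary curve, allow peripheral components where $n_i>0$, and work modulo boundary twists. We sum $z^k/a$ over these objects in two ways.

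First use the tracks above, with the far side of each $c_i$ replaced by a single band of weight $n_i$ with a free end. The result is $\hat nF/\prod(z)_{n_i}$.

Next use a fixed embedded track. It has a switch on each of the three seams and, in each hexagon, a band joining each pair of seams. These six bands form three peripheral loops. On each of the $r$ loops with $n_i>0$, insert a switch from which a band leaves for the boundary interval. Every object is a system on this track, in a unique way, after enough twisting. Its crossings are again its linked pairs of lifts.

Balanced weights exist and are unique up to adding integer multiples of the three loops, so they are described by one parameter per loop. A twist adds $n_i$ to the $i$-th parameter. If $n_i=0$, we adjust that parameter by adding peripheral curves, which cross nothing. Let the three parameters tend to infinity. The weights of $3+r$ switches and $6+r$ bands then tend to infinity, and Lemma 3.1 gives $\hat n(z)_\infty^{-3}/\prod(z)_{n_i}$. This proves the claim.

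*Conclusion.* Write $(z)_\infty^{-d}=\sum p_d(k)z^k$. By (3.1) and the claim, there are at most $\hat n\,p_d(k)$ orbits of multicurves with $k$ self-intersections. Meinardus' theorem [An, Chapter 6] gives
$$p_d(k)\le C(k+1)^{-(d+3)/4}e^{\pi\sqrt{2qk}}.$$
Take $\Omega(k)=\exp(-2\pi^2q\max(k-K,0)/T)$. Since $\pi\sqrt{2qk}\le T+\pi^2q(k-K)/T$, we get
$$\sum_kp_d(k)\Omega(k)\le CT^{-(d+1)/2}e^T.$$
If some $n_i$ is positive, apply Lemma 3.2 to the track of each pattern, with $N\ge T$, and let $N\to\infty$. This gains the required factor $T^{-1/2}$. If all the $n_i$ vanish, the curve lies in one pair of pants, and the claim bounds the count by $Ce^{T/\sqrt2}$. ∎

**Proposition 3.4.** *Let $L\ge T\ge2$ and $R=L/T$. Then $n_X(L,K)\le CR^dT^{d/2-1}e^T$. Moreover, for each $\eta>0$ there is $A$ with the following property. For $T\ge A$, all but $\eta R^dT^{d/2-1}e^T$ of these curves satisfy $\ell_{\varphi X}(\gamma)\le AT$ for some $\varphi\in\mathrm{Mod}$ with $I(X,\varphi X)\le AR$.*

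*Proof.* Given such a curve, put $\mu=\gamma/T+\mathcal L_X/R$. This current is filling and $\Lambda(\mu)\le2$. By (D), there is $Y$ with $\ell_Y(\mu)\le C$, so that $\ell_Y(\gamma)\le CT$ and $I(X,Y)\le CR$.

Let $P$ be a Bers pants decomposition of $Y$. The collar lemma [Bu] gives $i(\mu,c_i)\le C$, that is,
$$n_i=i(\gamma,c_i)\le CT,\qquad l_i=\ell_X(c_i)\le CR.\tag{3.2}$$
If $Y$ has systole less than a small $\epsilon$, then moreover some $n_i$ is at most $CT/|\log\epsilon|$.

We next control twisting. If $D\in D_P$ twists $m_i$ times around $c_i$, then
$$\ell_X(\gamma)+\ell_X(D\gamma)\ge(|m_i|-C)\,n_il_i.\tag{3.3}$$
To see this, let $\tau_1,\dots,\tau_{n_i}$ be the signed lengths of the projections to $\tilde c_i$ of the lifts of $\gamma$ that cross it, up to translation. Consider the intervals at infinity cut off by the other boundary lines of the two adjacent lifted pants. Each projects to a segment of length at most $l_i$. A lift of $D$ preserves these intervals on one side and shifts them by $m_i$ periods on the other. So $D$ changes each $\tau_j$ by $m_il_i$, up to an error $2l_i$.

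On the other hand, $\tilde\gamma$ stays $c$-close to the corresponding lift of $c_i$ for a time at least $|\tau_j|-C$. If $c$ is small compared with the systole of $X$, distinct lifts of $c_i$ cannot stay $2c$-close for longer than $l_i+1$. Hence $\ell_X(\gamma)\ge\sum_j(|\tau_j|-Cl_i)$, and (3.3) follows.

By (3.2) and (3.3), an orbit of $D_P$ contains at most $\hat n^{-1}\prod(CL/l_i)$ curves of length at most $L$. By Lemma 3.3, given $P$ and $(n_i)$, there are at most $CT^{-1}e^T\prod(R/l_i)$ curves.

Up to a constant, $\prod(R/l_i)$ counts the simple multicurves $\sum t_ic_i$ with $1\le t_i\le CR/l_i$. By (E), its sum over $P$ is $O(R^d)$. There are $O(T^{d/2})$ choices of $(n_i)$, which proves the first assertion.

Only $O(T^{d/2}(|\log\epsilon|^{-1}+T^{-1}))$ of these choices occur when $Y$ has systole less than $\epsilon$. In the other cases, Mumford compactness shows that $Y$ is $C_\epsilon$-bi-Lipschitz to some $\varphi X$. ∎

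This proves Theorem 1.4 for $L\ge T$. For $L<T$, it follows from Huber's theorem.

## 4. Currents of maximal entropy

**Theorem 4.1.** *Every current satisfies $H(\mu)\le\Lambda(\mu)$. If $H(\mu)=\Lambda(\mu)=1$, then $\mu=\mathcal L_Y$ for some $Y$.*

We follow [P] in puncturing the surface, but we do so in a large cover. Fix $\mu$, and choose $p\in X$ on no closed geodesic and such that the geodesics through $p$ have $\mu$-measure zero. Almost every point will do.

**Lemma 4.2.** *Let $\xi_1,\dots,\xi_4\in\partial\mathbb H$ be cyclically ordered, and let $N\ge1$. There are convex quadrilaterals $Q_1,\dots,Q_N\subset\mathbb H$, whose vertices are lifts of $p$ arbitrarily close to $\xi_1,\dots,\xi_4$, with the following property. The space $W$ obtained from their disjoint union by identifying all the vertices embeds, by the projection from $\mathbb H$ after suitable deck translations, in a finite cover of $X$.*

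*Proof.* Fix a lift $\tilde p$ and $4N$ distinct points $\eta_{ij}\in\partial\mathbb H$. Axes are dense in the space of geodesics. So there are deck transformations $g_{ij}$ with $g_{ij}\tilde p$ close to $\xi_i$ and $g_{ij}^{-1}\tilde p$ close to $\eta_{ij}$. Let $Q_j$ have the vertices $g_{ij}\tilde p$. Its sides and diagonals are very long. Seen from $p$, the $4N$ corners are very thin and point in distinct prescribed directions.

The natural map $W\to X$ develops to a map $\widetilde W\to\mathbb H$. Two distinct points of $\widetilde W$ are joined by a broken geodesic whose angles are bounded below, and whose segments, other than the first and last, are very long. The image of such a path has distinct endpoints. Thus $W$ embeds in $\pi_1(W)\backslash\mathbb H$. By Scott's theorem [Sc], a compact subset of a cover with finitely generated fundamental group embeds in an intermediate finite cover. ∎

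*Proof of Theorem 4.1.* Put
$$\Phi(x)=-\int_0^x\log(1-e^{-u})\,du,\qquad\Delta(x,y)=\frac{\pi^2}6-\Phi(x)-\Phi(y)+xy.$$
The function $\Phi'$ is a decreasing involution of $(0,\infty)$ with integral $\pi^2/6$. Comparing areas shows that $\Delta\ge0$, with equality exactly when $e^{-x}+e^{-y}=1$. For $z=e^{-1/S}$ we have $(z)_n^{-1}\le e^{S\Phi(n/S)}$.

Take a cover $X'$ of degree $D$ as in Lemma 4.2, or any finite cover if $N=0$. Puncture it at the vertex of $W$, or at any lift of $p$ if $N=0$. Cut the complement of the quadrilaterals into ideal triangles. The resulting decomposition has $E=3(Dq+1)-N$ edges and $2E$ corners.

Form a track with a switch for each edge and a band for each pair of sides of each polygon. A closed geodesic of $X'$ gives a route whose weights are at most a constant times its length. Let $x_j',y_j'$ be the weights of the two bands joining opposite sides of $Q_j$. The geodesic has at least $\sum x_j'y_j'$ self-intersections in addition to the crossings of its route.

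Assign to each edge an adjacent corner, injectively, and use $(z)_n\le(z)_m$ for $n\ge m$. By Lemma 3.1, the unoriented geodesics with given weights satisfy
$$\sum z^{k(\gamma)}\le(z)_\infty^{-E}\prod_j\frac{z^{x_j'y_j'}}{(z)_{x_j'}(z)_{y_j'}}.$$

Apply this with $z=e^{-1/S}$ to the curves for which $\gamma/S$ is close to the lift of $\mu$. That lift has entropy $DH(\mu)$ and intersection number $D\,i(\mu,\mu)$ with itself. The ratios $x_j'/S$ and $y_j'/S$ are close to the $\mu$-measures $x_j,y_j$ of the geodesics crossing opposite sides of $Q_j$. There are only polynomially many choices of weights. The lower bound in (C) therefore gives
$$D\Big(H(\mu)-\frac{i(\mu,\mu)}2-\frac{\pi^2q}2\Big)\le\frac{\pi^2}2-\sum_{j=1}^N\Delta(x_j,y_j).\tag{4.1}$$
Take $N=0$ and let $D\to\infty$. Applying the result to all multiples of $\mu$ gives $H(\mu)\le\Lambda(\mu)$.

In the case of equality, rescale so that $H(\mu)=i(\mu,\mu)=\pi^2q$. The left side of (4.1) is then zero. Only countably many points of $\partial\mathbb H$ are endpoints of a set of geodesics of positive measure. Choose the $\xi_i$ away from them. Then $(x_j,y_j)$ can be made arbitrarily close to the pair $(x,y)$ of measures in (A). Hence $N\Delta(x,y)\le\pi^2/2$ for all $N$, and $e^{-x}+e^{-y}=1$.

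In particular, $\mu$ has full support. Let $[\xi_1,\xi_2]$ shrink to an arbitrary point. Full support and cocompactness give $y\to\infty$, and so $x\to0$. Thus there are no exceptional points, and (A) applies. ∎

The upper bound in (C) and semicontinuity now give the following.

**Corollary 4.3.** *Let $A\ge1$, and let $\mathcal U$ be a neighbourhood of $\{\mathcal L_Y:I(X,Y)\le A\}$. For some $c>0$, there are $O(e^{(1-c)T})$ curves with $\Lambda(\gamma)\le T$, $\ell_X(\gamma)\le AT$ and $\gamma/T\notin\mathcal U$.*

## 5. Curves close to a Liouville current

In this section $Y$ ranges over a compact subset of $\mathcal T$, and $\ell=\ell_Y(\gamma)$. All constants and limits are uniform in $Y$, since they depend only on lower bounds for the systole and the spectral gap.

### 5.1. Random segments

Write $M=T^1Y=\pi_1(Y)\backslash PSL_2(\mathbb R)$, with Liouville probability $m$ and geodesic flow $v_t=va_t$. Let $u_x$ and $u^-_y$ be the unstable and stable horocycle flows. Let $\|f\|$ be the sum of the supremum and the Lipschitz constant of $f$. For $f$ of mean zero, put
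$$\xi_t(f)=\int_0^tf(v_s)\,ds,\qquad\gamma(f)=\int_\gamma f,\qquad\sigma^2(f)=\int_{\mathbb R}\int f(v_t)\overline{f(v)}\,dm\,dt.$$

We realize a vector of law $m$ as $v=v'u_x$, where $v'$ has law $m$ and $x$ is uniform in $[0,1]$. Let $\mathcal F_\tau$ be generated by $v'$ and the first $\lfloor\tau/\log2\rfloor$ binary digits of $x$. Write $\mathbb E_\tau$ for the conditional expectation. Expanding horocycle arcs equidistribute exponentially fast [KM]. Hence
$$\begin{aligned}&v_s\text{ varies by at most }Ce^{s-\tau}\text{ on an atom of }\mathcal F_\tau&&(s\le\tau),\\&|\mathbb E_\tau f(v_s)-m(f)|\le Ce^{-c(s-\tau)}\|f\|&&(s\ge\tau).\end{aligned}\tag{5.1}$$

If $h(u,v)$ has mean zero in each variable, then for $0\le s,\tau\le t$,
$$|\mathbb E_\tau h(v_s,v_t)-\mathbb Eh(v_s,v_t)|\le Ce^{-c(t-\tau)}\|h\|.\tag{5.2}$$
Indeed, conditioning halfway between $\max(s,\tau)$ and $t$ bounds each term by $Ce^{-c(t-\max(s,\tau))}\|h\|$. For $s\ge\tau$, applying (5.1) to $y\mapsto h(y,y_{t-s})$ also bounds the difference by $Ce^{t-s}e^{-c(s-\tau)}\|h\|$. One of the two bounds suffices.

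Fix $0<\epsilon\le1$. Let $\mathbb P_S$ be the uniform law on the curves with $S\le\ell\le S+\epsilon$, where $S$ is large.

**Lemma 5.1.** *(a) The number of these curves is asymptotic to $(e^\epsilon-1)e^S/S$. For smooth real $f$ of mean zero, $\gamma(f)/\sqrt\ell$ converges in law to a centred Gaussian of variance $\sigma^2(f)$.*

*(b) Parametrize $\gamma$ from a uniformly random point. It can be coupled with a vector $v$, whose law is at most $Cm$, so that $\operatorname{dist}(v_t,\gamma(t))\le Ce^{-\min(t,S-t)}$ for $0\le t\le S$.*

*Proof.* For (b), choose $v$ uniformly in the tube $\{\gamma(t)u_y^-u_x:|y|\le c,\ |x|\le ce^{-S}\}$, whose volume is comparable to $Se^{-S}$. In the universal cover, $v_S$ is at bounded distance from $gv$, where $g$ is the corresponding deck transformation. So the tubes overlap boundedly, and (b) follows from the count in (a).

For (a), we use the argument of Margulis [Ma]. Let $\phi\ge0$ be a smooth bump near the identity, and put $h(u,v)=\sum_{g\in\pi_1(Y)}\phi(u^{-1}gv)$. Unfolding writes $h(v,v_S)\,dm$ as a sum, over closed geodesics, of measures supported in such tubes.

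In the coordinates above, the argument of $\phi$ is $u_{-x}u^-_{-y(1-e^{-\ell})}u_{xe^\ell}a_{S-\ell}$. A primitive geodesic therefore has mass proportional to $\ell e^{-\ell}(\chi(\ell-S)+o(1))$, where $\chi(t)=\iint\phi(u_y^-u_xa_{-t})\,dx\,dy$. With the same constant of proportionality, the mean of $h$ is $\int\chi$. Non-primitive geodesics are negligible.

By (5.1), the flow is exponentially mixing of all orders. Joint cumulants therefore decay exponentially in the spread of the times [BG]. It follows that $v$, $v_S$ and $\xi_S(f)/\sqrt S$ are asymptotically independent, and that the last is asymptotically Gaussian. So, for bounded Lipschitz $F$ and a standard Gaussian $\mathsf N$,
$$\sum_\gamma\ell e^{-\ell}\chi(\ell-S)\,F\big(\gamma(f)/\sqrt\ell\big)\longrightarrow\mathbb EF(\sigma(f)\mathsf N)\int\chi.$$
Since $\chi$ is an arbitrary bump with small support, (a) follows. ∎

**Lemma 5.2.** *For real $f$ of mean zero, the mean of $e^{\gamma(f)}$ under $\mathbb P_S$ is at most $Ce^{CS\|f\|^2}$. For each $\eta>0$, it is at most $C_\eta\exp\big(S(\frac12\sigma^2(f)+\eta\|f\|^2)\big)$ if $\|f\|\le c_\eta$.*

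*Proof.* By Lemma 5.1(b), we may replace $\gamma(f)$ by $\xi_S(f)$. Fix $B\ge1$. By (5.1), the martingale difference $D_j=(\mathbb E_{jB}-\mathbb E_{(j-1)B})\xi_S(f)$ is the integral of $f$ over the $j$-th block of time, up to $O(\|f\|)$. Azuma's inequality gives the first bound.

By (5.2), the conditional variance of $D_j$ is at most $B\sigma^2(f)+C\sqrt B\|f\|^2$. A centred variable $D$ satisfies $\log\mathbb Ee^D\le\frac12e^{\sup|D|}\mathbb ED^2$. Taking $B$ large and then $\|f\|$ small gives the second bound. ∎

### 5.2. Crossings and the spectrum

Let $\psi(\theta)$ be a function of $|\sin\theta|$, and put $\hat\psi(n)=\int_0^{2\pi}\psi(\theta)|\sin\theta|e^{in\theta}d\theta$. This vanishes for odd $n$. Summing over the angles of the self-intersections of $\gamma$, define
$$Q_\psi(\gamma)=\frac{\pi^2q}{\ell}\sum\psi(\theta)-\frac{\ell}8\hat\psi(0).$$
In particular, $Q_1=(\Lambda^2-\ell^2)/(2\ell)$.

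Suppose that $\psi$ is smooth and vanishes near $0$ and $\pi$. Fix an even bump $\rho\ge0$ of integral $1$, and let $k_\theta$ denote rotation by $\theta$. Define $\phi(a_sk_\theta a_{-t})=\rho(s)\psi(\theta)\rho(t)$, extended by zero, and put
$$h_\psi(u,v)=\frac{\pi^2q}2\sum_{g\in\pi_1(Y)}\phi(u^{-1}gv)-\frac{\hat\psi(0)}8.$$
Haar measure in these coordinates is $|\sin\theta|\,ds\,d\theta\,dt$, and $M$ has volume $4\pi^2q$. So $h_\psi$ is smooth and symmetric, has mean zero in each variable, and satisfies
$$Q_\psi(\gamma)=\frac1\ell\int_\gamma\int_\gamma h_\psi.$$

Decompose the functions of mean zero on $M$ into irreducible representations, with unit vectors $e_n$ of weight $n$ under rotation. Each representation has a parameter $\lambda=s(1-s)$.

- There is one spherical representation for each positive Laplace eigenvalue $\lambda$.
- For each integer $s\ge1$, there are conjugate pairs of discrete series, with weights $n\ge s$ and $n\le-s$. For $s\ge2$, Riemann–Roch gives $(2s-1)q$ such representations in all.

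The generator of the flow sends $e_n$ to $c_ne_{n+1}-c_{n-1}e_{n-1}$, where $4c_n^2=\lambda+n(n+1)$. If $\rho*$ denotes convolution along the flow, then
$$h_\psi=\frac18\sum_{\text{representations}}\ \sum_n\hat\psi(n)\,(\rho*e_n)\otimes\overline{(\rho*e_n)}.\tag{5.3}$$
Since $\phi$ is smooth, the $C^1$ norm of the inner sum decays faster than any power of $|\lambda|$.

Both $\gamma(\cdot)$ and $\sigma^2$ vanish on derivatives along the flow. Put $V_n=\sigma^2(e_n)$, with $V_n=0$ for absent weights. For odd $n$ we obtain
$$(\lambda+n(n+1))V_{n+1}=(\lambda+n(n-1))V_{n-1},\tag{5.4}$$
and $|\gamma(e_n)|^2$ obeys the same recursion. Discrete series with odd $s$ therefore contribute nothing.

In the other cases, the initial value is the classical integral $V_0=\int P_{-s}(\cosh t)\,dt$ or $V_s=\int\cosh^{-2s}(t/2)\,dt$ (compare [LRS]). Together with (5.4), it gives, for the even weights that occur,
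$$V_n=\iota\,\frac{\Gamma(\frac{|n|+s}2)\,\Gamma(\frac{|n|+1-s}2)}{\Gamma(\frac{|n|+1+s}2)\,\Gamma(\frac{|n|+2-s}2)}\sim\frac{2\iota}{|n|}.\tag{5.5}$$
Here $\iota=1$ in the spherical case and $\iota=2$ in the discrete case.

Let $f_1,f_2,\dots$ list a basis of real non-constant Laplace eigenfunctions, together with the real and imaginary parts of the vectors $e_s$ for even $s$. Scale them to be orthonormal for $\sigma^2$, and let $\lambda_j$ be their parameters. We list first the $d$ functions with $\lambda_j=-2$, and order the others by $|\lambda_j|$. With $\zeta_j=\gamma(f_j)/\sqrt\ell$, we have shown that
$$Q_\psi(\gamma)=\sum_j\alpha_j(\psi)\,\zeta_j^2,\qquad\alpha_j(\psi)=\frac18\sum_n\hat\psi(n)V_n.\tag{5.6}$$
The $\alpha_j(\psi)$ decay faster than any power of $|\lambda_j|$, while $\|f_j\|$ grows at most polynomially.

For $\psi=1$ and even $n$, we have $\hat\psi(n)=4/(1-n^2)$. By (5.4) and (5.5), the sum defining $\alpha_j$ then telescopes:
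$$\alpha_j(1)=\frac14\sum_{n\text{ odd}}\frac{V_{n-1}-V_{n+1}}n=\frac1{4\lambda_j}\sum_{n\text{ odd}}\big((n+1)V_{n+1}-(n-1)V_{n-1}\big)=\frac1{\lambda_j}.$$
By (5.5) and Stirling's formula, $\sum_{n\text{ even}}V_n^2$ is uniformly bounded. Hence
$$\alpha_j(\psi)\to1/\lambda_j\ \text{ uniformly in }j,\text{ as }\psi\to1\text{ in }L^2.\tag{5.7}$$

The vector $\zeta=(\zeta_1,\dots,\zeta_d)$ has a geometric meaning. A harmonic Beltrami differential $\beta$, viewed as a function on $M$, is an extreme weight vector with $s=2$. The derivative of $\ell$ in the direction $\beta$ is $\gamma(\operatorname{Re}\beta)$. Since $V_2=8/3$, we have $\sigma^2(\operatorname{Re}\beta)=|\beta|_{WP}^2/(3\pi q)$. Thus
$$|\zeta|^2=3\pi q\,|\nabla\ell|^2/\ell.\tag{5.8}$$

We also need to count the loops of a random geodesic. Consider an oriented closed geodesic of length $l$ and primitive length $l_0$. The lines that run alongside its axis at distance $p$ have measure $2l_0\,d(\cosh p)$, modulo translation. Such a line meets its translate if $\sinh p\sinh(l/2)<1$. The angle $\theta$ and the length $t_l(\theta)$ of the resulting loop satisfy
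$$\sin\tfrac\theta2=\sinh p\sinh\tfrac l2,\qquad\cosh\tfrac l2=\cosh\tfrac{t_l(\theta)}2\cos\tfrac\theta2.$$
Write $2\,d(\cosh p)=w_l(\theta)\,d\theta$. Then
$$\int_0^\pi w_l=\frac4{e^l-1},\qquad w_l=2e^{-l}\sin\theta\,(1+O(e^{-l})),\qquad t_l=l-2\log\cos\tfrac\theta2+O(e^{-l}).$$
For an even function $F$, unfolding gives
$$\int_{\mathbb R}F(t)\int h_\psi(v,v_t)\,dm\,dt=\frac14\sum l_0\int_0^\pi\psi\,w_l\,(F*\rho*\rho)(t_l)\,d\theta-\frac{\hat\psi(0)}8\int F.\tag{5.9}$$
The sum is over all oriented closed geodesics, primitive or not.

### 5.3. Small angles

Fix a smooth nondecreasing function $\vartheta$, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. For dyadic $\delta\le1/4$, put
$$\Psi_\delta=\vartheta(|\sin\theta|/\delta),\qquad\psi_\delta=\Psi_\delta-\Psi_{2\delta}\ge0,\qquad B=C_1\log(1/\delta),$$
where $C_1$ is a large constant.

**Lemma 5.3.** *If $\delta\ge S^{-2}$ and $p\ge B$, then*
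$$\|Q_{\psi_\delta}\|_{L^p(\mathbb P_S)}\le C\big(pB\delta+(pB)^{3/2}S^{-1/2}\big).$$
*Moreover, the expected number of self-intersections with $|\sin\theta|\le4S^{-2}$ is bounded.*

*Proof.* Write $h=h_{\psi_\delta}$. The support of $\phi$ has measure $O(\delta^2)$. The matrix entries $a,b,c,d$ of $a_sk_\theta a_{-t}$ satisfy $e^{s-t}=|a/d|$, $e^{s+t}=|b/c|$ and $\sin^2\theta=4|abcd|$. It follows that the derivatives of $h$ of order $r\ge0$ are $O(\delta^{-r})$. Put
$$\|f\|_*=\sup|f|+\delta\operatorname{Lip}f,\qquad F_\tau(y)=\int_0^\tau h(v_s,y)\,ds.$$

*Linear statistics.* Suppose that $m(f)=0$, $\|f\|_*\le C$ and $m(|f|)\le C\delta^2$. For $\tau\le S$, consider the martingale differences of $\xi_\tau(f)$ at the times $jB$. By (5.1), up to an error $O(\delta^2)$, the $j$-th involves only times in $[(j-2)B,(j+1)B]$. It is thus $O(B)$. For $j\ge3$, its conditional variance given $\mathcal F_{(j-3)B}$ is $O(B^2\delta^2)$.

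Bernstein's inequality for martingales [F], applied to each residue class modulo $3$, gives $\|\xi_\tau(f)\|_{L^p}\le C(\delta\sqrt{pSB}+pB)$. Apply this to $f=\delta^{|\alpha|}\partial_y^\alpha h(\cdot,y)$ for $|\alpha|\le2$, and integrate in $y$. Sobolev's inequality on balls of radius $\delta$ costs a factor $C\delta^{-3/p}\le C$. Therefore
$$\big\|\,\|F_\tau\|_*\big\|_{L^p}\le C(\delta\sqrt{pSB}+pB).\tag{5.10}$$

*The quadratic statistic.* Let $U=\int_0^S\int_0^Sh(v_s,v_t)\,ds\,dt$ and $D_j=(\mathbb E_{jB}-\mathbb E_{(j-1)B})U$. Let $\tau$ be the point of $[0,S]$ closest to $(j-2)B$. We claim that
$$|D_j|\le CB(B+\|F_\tau\|_*).\tag{5.11}$$
On an atom of $\mathcal F_{(j-1)B}$, the function $F_\tau$ varies by at most $1$ in the norm $\|\cdot\|_*$. Split the square $[0,S]^2$ at $\tau$.

- Consider the part $s,t\le\tau$. Its values at two points $v,v^*$ of the atom differ by $\int_0^\tau(G(v_t)-G(v_t^*))\,dt$, where $G=F_\tau+F_\tau^*$. By (5.1), this is $O(1+\|F_\tau\|_*)$.
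- The mixed part is $2\int_\tau^SF_\tau(v_t)\,dt$. Times $t\le(j+1)B$ contribute $O(B(1+\|F_\tau\|_*))$. For later times, condition on $\mathcal F_{(jB+t)/2}$ and use (5.1). They contribute $O(1+\|F_\tau\|_*)$.
- In the part $s,t\ge\tau$, times up to $(j+1)B$ contribute $O(B^2)$. The others contribute $O(1)$, by (5.2).

This proves (5.11). The same estimates apply to $\mathbb E_0U-\mathbb EU$, and to $U-\mathbb E_{jB}U$ once $jB\ge S+2B$.

Martingale differences satisfy $\|\sum D_j\|_{L^p}^2\le p\sum\|D_j\|_{L^p}^2$ [Ri]. With (5.10), we get
$$\|U-\mathbb EU\|_{L^p}\le C\big(pB\delta S+(pB)^{3/2}S^{1/2}\big).$$
Also $|\mathbb EU|\le CSB\delta^2$. This follows from (5.9) and Huber's theorem for $|s-t|\le B$, and from mixing for $|s-t|\ge B$.

In the coupling of Lemma 5.1(b), we have $|\gamma(f)-\xi_S(f)|\le CB\|f\|_*$. Using this in each variable gives $|\ell Q_{\psi_\delta}(\gamma)-U|\le CB(B+\|F_S\|_*)$. The first assertion follows.

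*The smallest angles.* Let $\delta=S^{-2}$. Consider the pairs $(s,t)\in[0,S]^2$ with $|s-t|\ge c$ for which the base points of $v_s$ and $v_t$ are $C\delta$-close. A lift of the base point of $v_s$ at distance $r$ is approached this closely for a set of directions and times of measure $O(\delta^2e^{-r})$. Summing over lifts, the expected area of these pairs is $O(S^2\delta^2)$.

With probability at least $1/2$, both times of a given self-intersection of $\gamma$ lie in $[3\log S,S-3\log S]$. If $|\sin\theta|\le4\delta$, it then accounts for area at least $c\delta$, disjointly from the others. The expected number is thus $O(S^2\delta)=O(1)$. ∎

### 5.4. The weight of a hyperbolic surface

Let $\mathsf N_1,\mathsf N_2,\dots$ be independent standard Gaussians, and put $\mathsf N=(\mathsf N_1,\dots,\mathsf N_d)$.

**Proposition 5.4.** *There is a random variable $Q_Y$, independent of $\mathsf N$, with the following properties.*

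*(a) Under $\mathbb P_S$, the pair $(\zeta,\Lambda-\ell)$ converges in law to $(\mathsf N,Q_Y-\frac12|\mathsf N|^2)$.*

*(b) For $0\le x\le cS$, we have $\mathbb P_S(|\zeta|\le1,\ \Lambda-\ell\le-x)\le Ce^{-2x}$.*

*(c) $\mathbb Ee^{-Q_Y}=2^{1/2-q}(3/\pi)^{d/2}\,\Theta(Y)$.*

*Proof.* (a) By (5.6) and Lemmas 5.1 and 5.2, $Q_{\Psi_\delta}$ converges in law to $\sum\alpha_j(\Psi_\delta)\mathsf N_j^2$, jointly with $\zeta$. Lemma 5.3 with $p=B$ shows that
$$\|Q_1-Q_{\Psi_\delta}\|_{L^1}\le C(\delta^{1/2}+S^{-1/3}).$$
With Fatou's lemma, it also shows that the Gaussian sums converge in $L^2$ as $\delta\to0$. By (5.7), their limit is
$$Q=b+\sum_j\frac{\mathsf N_j^2-1}{\lambda_j},\qquad b=\lim_{\delta\to0}\sum_j\alpha_j(\Psi_\delta).$$
So $Q_1$, and hence $\Lambda-\ell$, converges in law to $Q$. Put $Q_Y=Q+\frac12|\mathsf N|^2$. This does not involve $\mathsf N$, since $\lambda_j=-2$ for $j\le d$.

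(b) We may assume that $10\le x\le S/5$. The event then implies $Q_1\le-0.9x$. Fix a small $\delta_0$, and write $Q_1=Q_{\Psi_{\delta_0}}+\sum_{\delta<\delta_0}Q_{\psi_\delta}$.

We always have $Q_{\psi_\delta}\ge-C\delta^2S$. So $Q_{\psi_\delta}\le-\delta^{1/4}x$ is possible only if $x\le C\delta^{7/4}S$. In that case, Lemma 5.3 with $p=\delta^{-1/4}x$ bounds the $L^p$ norm by $CB^{3/2}\delta^{1/2}x$. By Markov's inequality, the probability is at most $e^{-p}$. Hence the sum over $\delta<\delta_0$ is at least $-0.1x$, outside an event of probability $Ce^{-2x}$.

Write $\alpha_j=\alpha_j(\Psi_{\delta_0})$. By Lemma 5.2, $\exp(c\,\zeta_j^2/\|f_j\|^2)$ has bounded mean. Choose $J$ so that $\sum_{j>J}|\alpha_j|\,\|f_j\|^2$ is small. Hölder's inequality then gives $\sum_{j>J}|\alpha_j|\zeta_j^2\le0.1x$, outside an event of probability $Ce^{-2x}$.

On the event $|\zeta|\le1$, the terms with $j\le d$ contribute at least $-1$. For $j>d$ we have $1/\lambda_j\ge-1/12$, so $\alpha_j\ge-1/10$ by (5.7). It remains to bound the probability that $\sum_{j\le J}\zeta_j^2\ge6x$. Apply Chernoff's bound, using the second part of Lemma 5.2, along a fine net of directions in $\mathbb R^J$. For $x\le cS$ this gives $Ce^{-2x}$.

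(c) By (5.3), $\sum_j\alpha_j(\psi)=\int_{\mathbb R}\int h_\psi(v,v_t)\,dm\,dt$. Use (5.9) with $F=e^{-\eta|t|}$ and $\psi=\Psi_\delta$. Let $\eta\to0$, and then $\delta\to0$. Recall that
$$\frac{Z'}{Z}(1+\eta)=\sum\frac{l_0e^{-\eta l}}{e^l-1}=\frac1\eta+O(1).$$
The expansions of $w_l$ and $t_l$ allow dominated convergence in $\theta$, and give
$$b=\lim_{\eta\to0}\Big(\frac{Z'}Z(1+\eta)-\frac1\eta\Big)+\int_0^\pi\sin\theta\,\log\cos\tfrac\theta2\,d\theta.$$
The last integral equals $-1$. With $z=s(s-1)$, this says that $b$ is the limit at $s=1$ of $\frac1{2s-1}\frac{Z'}Z(s)-\frac1z$.

By the resolvent trace formula [He], the increments of $\sum(\lambda+z)^{-1}$, summed over all Laplace eigenvalues, are those of $\frac1{2s-1}\frac{Z'}Z(s)-q\frac{\Gamma'}\Gamma(s)$. The negative $\lambda_j$ contribute to $\sum(\frac1{\lambda_j+z}-\frac1{\lambda_j})$ the amount
$$q\sum_{n=2,4,\dots}\Big(\frac1n+\frac1{n-1}-\frac1{n-s}-\frac1{n+s-1}\Big)=q\Big(\frac{\Gamma'}\Gamma(s)-\frac{\Gamma'}\Gamma(1)+\frac\pi2\cot\frac{\pi s}2\Big).$$
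For $1<s<2$, it follows that
$$-2\frac d{dz}\log\mathbb Ee^{-zQ/2}=b+\sum_j\Big(\frac1{\lambda_j+z}-\frac1{\lambda_j}\Big)=\frac1{2s-1}\frac{Z'}Z(s)-\frac1z+\frac{\pi q}2\cot\frac{\pi s}2.$$
Integrating from $s=1$ gives
$$\big(\mathbb Ee^{-zQ/2}\big)^{-2}=\frac{Z(s)}{zZ'(1)}\Big(\sin\frac{\pi s}2\Big)^{(2s-1)q}\exp\Big(-2q\int_1^s\log\sin\frac{\pi u}2\,du\Big).$$
The left side equals $(1-z/2)^d(\mathbb Ee^{-zQ_Y/2})^{-2}$. As $s\to2$, the integral tends to $-\log2$, and $\sin(\pi s/2)/(1-z/2)$ tends to $\pi/3$. This proves (c). ∎

## 6. The asymptotic formula

We first count curves in a compact set of currents, and then remove the compactness.

### 6.1. The local count

Fix $A>1$, and let $\mathcal K=\{Y:I(X,Y)\le A+1\}$. Choose $A'$ so that $2\ell_X\le A'\ell_Y$ for all $Y\in\mathcal K$. Fix a metric on the space of currents.

Consider the curves with $\Lambda\le T$ and $\ell_X\le A'T$. Call such a curve *good* if $\gamma/T$ is within $\eta_T$ of $\{\mathcal L_Y:I(X,Y)\le A'\}$. By Corollary 4.3, we can let $\eta_T\to0$ so slowly that only $O(e^{T-\sqrt T})$ of these curves are not good. This is negligible in everything that follows.

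For good $\gamma$, let $W_\gamma$ be the set of $Y$ with $I(X,Y)\le A'+1$ at which $|\zeta|\le1$. By (B), the function $Y\mapsto\ell_Y(\gamma)/T$ is $C^2$-close to some $I(\cdot,Y_0)$. By (5.8), $W_\gamma$ is therefore asymptotically a ball of radius $\sqrt{3\pi q/T}$, close to $Y_0$. If $\omega_d$ is the volume of the Euclidean unit ball, then
$$\operatorname{vol}(W_\gamma)\sim\omega_d(3\pi q/T)^{d/2}.\tag{6.1}$$
Moreover, $\gamma/T$ is uniformly close to $\mathcal L_Y$ for $Y\in W_\gamma$.

For $Y\in\mathcal K$, let $\mathcal N(Y)$ be the set of good curves with $Y\in W_\gamma$. Up to negligibly many curves, it is defined by the conditions $\Lambda\le T$, $|\zeta|\le1$ and $\ell_Y\le(1+c)T$. By Lemma 5.1(a) and Proposition 5.4(b),
$$\#\{\gamma\in\mathcal N(Y):|\ell_Y(\gamma)-T|\ge x\}\le Ce^{-x/2}\,e^T/T.\tag{6.2}$$
We can therefore sum Proposition 5.4(a) over short windows of lengths. Uniformly on $\mathcal K$,
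$$\#\mathcal N(Y)\sim\frac{e^T}T\int_{\mathbb R}e^x\,\mathbb P\big(|\mathsf N|\le1,\ Q_Y-\tfrac12|\mathsf N|^2\le-x\big)\,dx=\frac{e^T}T\,\frac{\omega_d}{(2\pi)^{d/2}}\,\mathbb Ee^{-Q_Y}.$$
By Proposition 5.4(c), this reads
$$\frac{\#\mathcal N(Y)}{\omega_d(3\pi q/T)^{d/2}}\sim c_g\,T^{d/2-1}e^T\,\Theta(Y).\tag{6.3}$$

For any function $F$ on good curves,
$$\sum_\gamma F(\gamma)\operatorname{vol}(W_\gamma)=\int\sum_{\gamma:\,Y\in W_\gamma}F(\gamma)\,dY.\tag{6.4}$$
If $F$ is supported on $\{\ell_X\le AT\}$, only $Y\in\mathcal K$ contribute for large $T$. Since $A$ is arbitrary, (6.1), (6.3) and (6.4) prove the following.

**Proposition 6.1.** *For every continuous, compactly supported function $F$ on currents,*
$$\frac1{T^{d/2-1}e^T}\sum_{\Lambda(\gamma)\le T}F(\gamma/T)\longrightarrow c_g\int_{\mathcal T}F(\mathcal L_Y)\,\Theta(Y)\,dY.$$

The level sets of $I(X,\cdot)$ have measure zero, so Theorem 1.2 follows.

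### 6.2. All ranges

Put $W(R)=\int_{I(X,Y)\le R}\Theta(Y)\,dY$. The next statement contains Theorem 1.1.

**Theorem 6.2.** *As $\min(T,L-T)\to\infty$, we have $n_X(L,K)\sim c_gT^{d/2-1}e^TW(L/T)$. Moreover, $W(R)/R^d$ has a finite positive limit $W_\infty$ as $R\to\infty$.*

*Proof.* Passing to subsequences, we may assume that $R=L/T$ converges in $[1,\infty]$. If the limit lies in $(1,\infty)$, we apply Proposition 6.1.

*The case $R\to1$.* Put $y=L-T$, which tends to infinity, and $J(Y)=T(I(X,Y)-1)$. We use (6.4) with $F$ the indicator of $\ell_X\le L$. Only $Y$ in a shrinking neighbourhood of $X$ contribute.

There, $J\sim T\operatorname{dist}(X,Y)^2/(6\pi q)$. For $\gamma\in\mathcal N(Y)$, the gradient of its length at $Y$ is $O(\sqrt T)$. Taylor's formula at $Y$ and (B) give
$$\ell_X(\gamma)=\ell_Y(\gamma)+(1+o(1))J+O(\sqrt J).$$
Fix $\eta>0$ and distinguish three regions.

- If $J\le(1-\eta)y$, then by (6.2) almost all of $\mathcal N(Y)$ satisfies $\ell_X\le L$.
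- If $J\ge(1+\eta)y$, the condition $\ell_X\le L$ forces $\ell_Y\le T-c_\eta J$. By (6.2), this holds for a proportion $O(e^{-c_\eta J/2})$ of $\mathcal N(Y)$. The integral of that proportion is $O_\eta(T^{-d/2})$, which is negligible compared with $W(R)\asymp(y/T)^{d/2}$.
- The remaining shell has volume $O(\eta W(R))$.

The formula now follows from (6.1) and (6.3).

*The case $R\to\infty$.* Fix $\eta>0$, and take $A$ from Proposition 3.4. By properness, there is a continuous function $\chi\ge0$, compactly supported in the filling currents, such that $\bar\chi=\sum_{\varphi\in\mathrm{Mod}}\chi\circ\varphi$ is at most $1$ everywhere and equals $1$ near $\{\mathcal L_Y:I(X,Y)\le A\}$.

Let $n^\chi$ and $W^\chi$ be defined like $n_X$ and $W$, with the extra weights $\bar\chi(\gamma/T)$ and $\bar\chi(\mathcal L_Y)$. Unfolding gives
$$n^\chi=\sum_{\Lambda(\gamma)\le T}\chi(\gamma/T)\,\#\{\varphi:\ell_X(\varphi\gamma/T)\le R\}.$$
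Let $w_\chi=\int\chi(\mathcal L_Y)\,\mathfrak m(\mathcal L_Y)\,\Theta(Y)\,dY$, which is positive. By (E) and Proposition 6.1,
$$n^\chi\sim c_gT^{d/2-1}e^T\,w_\chi R^d,\qquad W^\chi(R)\sim w_\chi R^d.$$

Next we remove the weights. In Proposition 3.4 there are $O_A(R^d)$ mapping classes $\varphi$, by (E). For each of them, Corollary 4.3 leaves $O(e^{(1-c)T})$ curves with $\bar\chi(\gamma/T)<1$. Hence, as $T\to\infty$ and uniformly in $R\ge1$,
$$0\le n_X(L,K)-n^\chi\le(\eta+o(1))\,R^dT^{d/2-1}e^T.$$
Let $T\to\infty$ in this inequality with $R$ fixed. Proposition 6.1 gives
$$0\le c_g\big(W(R)-W^\chi(R)\big)\le\eta R^d$$
for every $R>1$. Since $\eta$ is arbitrary, both assertions follow. ∎

## 7. Corollaries and questions

*Proof of Corollary 1.3.* For bounded $K$, this is Mirzakhani's theorem. If $K\to\infty$ and $K=o(L^2)$, Theorem 6.2 gives
$$n_X(L,K)/L^d\sim c_gW_\infty T^{-d/2-1}e^T.$$
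The right side does not depend on $L$. Taking $L$ much larger shows that it is also asymptotic to $\mathfrak c_X(K)$. This proves the first assertion, and shows that Theorem 1.4 is optimal.

If $K=\varepsilon L^2$ with $\varepsilon<\kappa$, the ratio $n_X(L,K)/(\mathfrak c_X(K)L^d)$ tends to $W(R)/(W_\infty R^d)$, where $R=\sqrt{\kappa/\varepsilon}$. The functions $\Theta$ and $I(X,\cdot)$ are real-analytic, and $I(X,\cdot)$ has no critical value above $1$. So this limit is real-analytic in $R>1$. It tends to $0$ as $R\to1$, and hence equals $1$ only on a discrete set. ∎

Near the other end of the range, the integral in Theorem 1.1 can be evaluated using (B).

**Corollary 7.1.** *If $L-T\to\infty$ and $L-T=o(L)$, then*
$$n_X(L,K)\sim\frac{2^{1/2-q}}{(3g-3)!}\,\sqrt{\frac{Z_X'(1)}{Z_X(2)}}\,\Big(\frac{3(L-T)}{\pi}\Big)^{3g-3}\,\frac{e^T}{T}.$$

Our argument gives no error term, and it does not isolate the geodesics with exactly $K$ self-intersections. It would be interesting to know whether the corresponding local formula holds, and what replaces $\Theta$ on surfaces with cusps or boundary.
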